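# The Laplace Spectrum vs. the Geodesic Flow on Spherical Space Forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S^n/\Gamma$ be a spherical space form whose deck group contains a Clifford translation of order other than one or three. We prove that every closed Riemannian manifold isospectral to it has constant curvature one, with no upper bound on the dimension. It suffices that the square roots of the eigenvalues agree up to an error tending to zero. Consequently every homogeneous spherical space form, except possibly $S^n$ and $S^n/\mathbf Z_3$, is determined by its spectrum among all closed Riemannian manifolds. The main step is a rigidity theorem for Zoll spheres with a free isometry of odd order. It follows from a sharp volume inequality along a fibration by closed geodesics.

## Section 1: Introduction

Let $M$ be a closed, connected Riemannian manifold. Write $0=\lambda_0<\lambda_1\le\cdots$ for the eigenvalues of its Laplacian on functions, and put $\mu_j(M)=\sqrt{\lambda_j}$. Two manifolds are *isospectral* if these sequences agree. We call them *asymptotically isospectral* if
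$$\mu_j(M)-\mu_j(M')\longrightarrow 0 .$$
A manifold is *spectrally determined* if every closed Riemannian manifold isospectral to it is isometric to it.

A *spherical space form* is a quotient $S^n/\Gamma$ of the unit sphere by a finite group of isometries acting freely. An isometry is a *Clifford translation* if it moves all points the same distance. The antipodal map and the Hopf rotations are examples.

Gornet [Gt] compared the information in the Laplace spectrum with the information in the lengths of closed geodesics. Her point of comparison for nilmanifolds was the Zoll sphere, which has the marked length spectrum of the round sphere without being round. As she observed, the Laplace spectrum is known to single out the round sphere in dimensions at most six. Our aim is to remove this dimension restriction for a large class of quotients of the sphere.

The restriction comes from the heat invariants. Berger and Tanno used them to show that constant curvature can be heard in dimensions at most five, and Tanno treated $S^6$ as well [T1]. From dimension seven on, the quadratic curvature invariant on which these proofs rest is indefinite. Tanno later proved that round spheres are spectrally isolated in every dimension [T2]. The global question is recorded as open in [LSS] and [LR].

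Other results in high dimensions restrict the competing manifolds. Ikeda [I2] distinguished the homogeneous spherical space forms among spherical space forms. Liu and Xu [LX] recently distinguished $\mathbf CP^n$ among Kähler manifolds. Here we make no assumption on the competitor.

**Main Theorem 3.2.2.** *Let $n\ge4$, and suppose that $\Gamma$ contains a Clifford translation of order other than $1$ or $3$. Any closed Riemannian manifold asymptotically isospectral to $S^n/\Gamma$ has constant curvature one, and is isospectral to $S^n/\Gamma$.*

**Corollary 5.1.** *Every homogeneous spherical space form other than $S^n$ and $S^n/\mathbf Z_3$ is spectrally determined.*

This gives infinitely many spectrally determined manifolds in each odd dimension $n\ge3$. The asymptotic statement is false for the sphere itself, because of the Zoll metrics (see Section 5).

**Table I: Manifolds asymptotically isospectral to $S^n/\Gamma$, $n\ge4$**

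| Hypothesis | Conclusion |
|---|---|
| $n$ odd, $\Gamma$ arbitrary | covered by a Zoll sphere, and $\pi_1$ has the order of $\Gamma$ |
| $\Gamma$ of even order | constant curvature one |
| $\Gamma$ of odd order, with a Clifford translation of order $\ge5$ | constant curvature one |
| $S^n/\Gamma$ homogeneous, $\Gamma\ne1,\mathbf Z_3$ | isometric to $S^n/\Gamma$ |

The proof passes through the geodesic flow, which is periodic by a theorem of Duistermaat and Guillemin. This is also the first step in [LX]. When $\Gamma$ has even order, the rest is largely a combination of known results: Radeschi and Wilking's solution of Berger's conjecture for spheres, the Blaschke conjecture for spheres, and the rigidity of projective spaces with closed geodesics due to Pries [P] and to Lin and Schmidt [LS].

When $\Gamma$ has odd order there is no antipodal map, and those results leave open that the universal cover is a nonround Zoll sphere. The main work of this paper is the following theorem, which rules this out.

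**Theorem 3.2.3.** *Let $M$ have odd dimension $n\ge5$, and suppose that its geodesic flow is periodic with least period $T$. Suppose that for some odd $q\ge5$, the unit vectors that return at time $T/q$ form a set of dimension at least $n$. Then $M$ has constant curvature.*

To prove it, we show that the short geodesics fibre the universal cover. We then bound the volume from below by the rotation of the Jacobi fields along the fibres. Equality forces the fibration to be isometric.

We do not settle the spectral problem for $S^n$, for $S^n/\mathbf Z_3$, or for the remaining groups of odd order.

Section 2 fixes notation and states the results we quote. Section 3 proves the Main Theorem assuming Theorem 3.2.3, which is proved in Section 4. Section 5 contains examples and consequences.

## Section 2: Background and Notation

### Section 2.1: Definitions

We write $SM$ for the unit tangent bundle and $\varphi^t$ for the geodesic flow. A number $T>0$ is a *period* if $\varphi^T=\mathrm{id}$. A manifold is *Zoll of length $L$* if every geodesic is closed with least period $L$. Self-intersections are allowed. A *Zoll sphere* is a Zoll manifold homeomorphic to a sphere.

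An isometry $\gamma$ *translates* a unit speed geodesic $c$ by $s$ if $\gamma c(t)=c(t+s)$ for all $t$. We use two standard facts.

**2.1.1.** A fixed point free isometry $\gamma$ of a closed manifold translates some geodesic by $\min_x d(x,\gamma x)$.

**2.1.2.** A diffeomorphism of finite order of a closed connected manifold preserves a Riemannian metric. Its fixed set is therefore a finite union of disjoint closed submanifolds, tangent to the fixed spaces of its differential. If its differential at one fixed point is the identity, then it is the identity.

### Section 2.2: Spherical Space Forms

Put $\rho=(n-1)/2$. The eigenvalues of $X=S^n/\Gamma$ have the form $k(k+n-1)$, with square root $k+\rho+O(1/k)$. By Ikeda's formula [I1], their multiplicities $d_k$ satisfy
$$F_\Gamma(z):=\sum_{k\ge0}d_kz^k=\frac1{|\Gamma|}\sum_{g\in\Gamma}\frac{1-z^2}{\det(1-zg)}.$$

The only involution that acts freely is $-1$. Hence $|\Gamma|$ is even if and only if $-1\in\Gamma$. The least period of $X$ is $\pi$ in that case and $2\pi$ otherwise. If $n$ is even, then $\Gamma\subset\{\pm1\}$.

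An element $g$ is a Clifford translation of displacement $\beta$ exactly when all its eigenvalues are $e^{\pm i\beta}$. A Clifford translation of order $q\ge2$ has a power of displacement $2\pi/q$.

**2.2.1 Lemma.** *Let $n=2m+1$ and $0<\beta<\pi$. The poles of $F_\Gamma$ at $e^{\pm i\beta}$ have order at most $m+1$. The coefficient of order $m+1$ is a nonzero constant, depending only on $n$ and the pole, times the proportion of elements of $\Gamma$ that are Clifford translations of displacement $\beta$.*

*Proof.* A nonreal eigenvalue of $g\in O(2m+2)$ has multiplicity at most $m+1$. Equality holds for $e^{i\beta}$ exactly when $\det(1-zg)=(1-2z\cos\beta+z^2)^{m+1}$. ∎

### Section 2.3: Periodic Geodesic Flows

Throughout this subsection $M$ is closed, of dimension $n\ge2$.

**2.3.1 Theorem (Duistermaat–Guillemin, Weinstein, Colin de Verdière).**

*(i) A number $T>0$ is a period if and only if $e^{iT\mu_j}$ converges as $j\to\infty$. The limit is then $i^\alpha$, where $\alpha$ is the number of conjugate points in $(0,T]$ along any geodesic, counted with multiplicity* [DG, §3].

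*(ii) If $e^{2\pi i(\mu_j-\rho)}\to1$, there is a self-adjoint pseudodifferential operator $\mathcal P$, commuting with $\Delta$, such that $\mathcal P-\sqrt\Delta$ has order $-1$ and the spectrum of $\mathcal P$ lies in $\rho+\mathbf Z$* [W2], [CdV].

*(iii) For such $\mathcal P$ and $\ell>0$, suppose that the fixed set of $\varphi^\ell$ in $SM$ is clean and that its components have dimension at most $d$. If $\chi$ is smooth and supported close enough to $\ell$, then*
$$\int\chi(t)\,e^{ist}\operatorname{Tr}e^{-it\mathcal P}\,dt=O\big(s^{(d-1)/2}\big)\qquad(s\to+\infty).$$
*The integral decays rapidly if the fixed set is empty* [DG, Theorems 1.1 and 4.5].

For the "if" part of (i), note that convergence makes $e^{iT\sqrt\Delta}$ a scalar plus a compact operator. Egorov's theorem then gives $\varphi^T=\mathrm{id}$.

**2.3.2 Theorem (Bott–Samelson, McCleary; see [FLS]).** *If the geodesic flow of $M$ is periodic, then $\pi_1(M)$ is finite, and the universal cover has the integral cohomology ring of a compact rank one symmetric space.*

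**2.3.3 Theorem (Radeschi–Wilking [RW]).** *A metric with all geodesics closed on a topological sphere of dimension at least four is Zoll.*

**2.3.4 Theorem (Berger, Kazdan, Weinstein, Yang; see [Bes, Appendix D], [Y]).** *Let $N$ be homeomorphic to a sphere. Suppose that for each $x\in N$, all geodesics from $x$ minimize up to time $\pi$ and meet at that time. Then $N$ is the unit sphere.*

## Section 3: The Laplace Spectrum vs. the Geodesic Flow

### §3.1 Preliminaries

Let $N$ be a Zoll sphere of length $L$ and dimension $n\ge4$. Its space of oriented geodesics $Q=SN/S^1$ is a closed symplectic manifold of dimension $2n-2$. Let $e$ be the Euler class of the circle bundle $SN\to Q$.

The next lemma goes back to Bott, Samelson, Weinstein and Yang. We include a proof that allows self-intersections and exotic spheres.

**3.1.1 Lemma.**

*(i) A closed geodesic of length $L$ has Morse index $n-1$, and has $n-1$ conjugate points in $(0,L)$.*

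*(ii) If $n=2m+1$, then $H^*(Q;\mathbf Z)$ is free of rank $2m+2$, and $\operatorname{vol}N=(L/2\pi)^n\operatorname{vol}S^n$.*

*Proof.* (i) All normal Jacobi fields are periodic. They lie in the null space of the index form and take every normal value at $t=0$. So the index of a closed geodesic equals the number of its interior conjugate points.

The energy on the free loop space $\Lambda N$ is Morse–Bott, with a copy of $SN$ at each length $kL$. If the first copy has index $\nu$, the $k$th has index $k\nu+(k-1)(n-1)$, which is at least $\nu+2$ for $k\ge2$. Hence $H_*(\Lambda N,N;\mathbf Z_2)$ is first nonzero in degree $\nu$. Since $\pi_j(\Lambda N,N)=\pi_{j+1}(N)$, the Hurewicz theorem gives $\nu=n-1$.

(ii) We have $H^j(SN)=0$ for $0<j<2m$. Restriction to a fibre $S_xN$ identifies $H^{2m}(SN)$ with $\mathbf Z$.

By the Gysin sequence, the cohomology of $Q$ below degree $2m$ has the powers of $e$ as a basis. The group $H^{2m}(Q)$ has a basis $e^m,u$, taking the values $0,1$ on the image $\sigma\in H_{2m}(Q)$ of the class of $S_xN$. Poincaré duality now gives the first assertion. Since the intersection form is unimodular of rank two, it also gives
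$$\Big|\int_Q e^{2m}\Big|=|\sigma\cdot\sigma|.$$

Intersect the images of $S_xN$ and $S_yN$ for generic $y$. Up to sign, $\sigma\cdot\sigma$ is the degree of the map $(t,v)\mapsto\exp_x(tv)$ on $(\mathbf R/L\mathbf Z)\times S_xN$. This degree is $\pm\sum(-1)^{\operatorname{index}}$, summed over the geodesics from $x$ to $y$ that are shorter than $L$.

By (i), these geodesics have index at most $n-1$, while all longer ones have index at least $2n-2\ge n+1$. The short ones therefore build a complex whose homology is that of $\Omega S^n$ in degrees at most $n-1$, and zero above. Its Euler characteristic is $2$. Weinstein's formula [W1],
$$\operatorname{vol}N=\tfrac12\Big|\int_Qe^{n-1}\Big|\,(L/2\pi)^n\operatorname{vol}S^n,$$
completes the proof. ∎

The following is essentially the theorem of Lin and Schmidt [LS].

**3.1.2 Proposition.** *If $N$ has a fixed point free isometric involution $\tau$, then $N$ is round and $\tau$ is its antipodal map.*

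*Proof.* Scale so that $L=2\pi$. Any two points lie on a closed geodesic, so $\operatorname{diam}N\le\pi$. By 2.1.1, $\tau$ translates a geodesic $c$ by its least displacement $s$. Since $2s\in2\pi\mathbf Z$, we get $d(x,\tau x)=\pi$ for every $x$.

Split the $2\pi$-periodic normal fields along $c$ as $H_+\oplus H_-$, according to the sign in $Y(t+\pi)=\pm d\tau\,Y(t)$. This splitting is orthogonal for the index form $I$. By minimality, $I\ge0$ on $H_+$. By 3.1.1(i), $I$ is therefore negative definite on a subspace $W\subset H_-$ of dimension $n-1$.

Suppose that $H_-$ contains a Jacobi field $Y\ne0$. Then $W\oplus\mathbf RY$ has dimension $n$, so it contains a nonzero field $w+aY$ vanishing at $0$, and hence at $\pi$. Let $Y^+\in H_+$ agree with this field on $[0,\pi]$. Then
$$0\le I(Y^+)=I(w+aY)=I(w).$$
Thus $w=0$ and $I(Y^+)=0$. As $I\ge0$ on $H_+$, the field $Y^+$ is Jacobi, so it equals $aY$ everywhere. This contradicts $H_+\cap H_-=0$.

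So every normal Jacobi field along $c$ lies in $H_+$. The involution $d\tau\circ\varphi^\pi$ of $SN$ then has identity differential at $c'(0)$, and by 2.1.2 it is the identity. Hence all geodesics from $x$ reach $\tau x$ at time $\pi=d(x,\tau x)$. Apply 2.3.4. ∎

**3.1.3 Lemma.** *Let $M$ have dimension $n\ge4$ and periodic geodesic flow of least period $T$. Let $N$ be its universal cover. If $n$ is even, assume that the closed geodesics of length $T$ are not contractible. Then $N$ is a Zoll sphere, and its length $L$ is given as follows.*

*(i) If $|\pi_1(M)|$ is even, then $L=2T$ and $N$ is round.*

*(ii) If $|\pi_1(M)|$ is odd, then $L=T$.*

*Proof.* On $SN$ the map $\varphi^T$ covers the identity of $SM$, so $\varphi^T=d\tau$ for a deck transformation $\tau$. Conjugating by $v\mapsto-v$ gives $\tau=\tau^{-1}$.

If $n$ is odd, $N$ is an integral homology sphere by 2.3.2.

If $n$ is even, then $\tau\neq1$ by assumption, so $\tau$ has no fixed point. The map $d\tau=\varphi^T$ is homotopic to the identity, and $H^j(N)\to H^j(SN)$ is injective for $j<n$. So $\tau$ acts trivially on cohomology below degree $n$. If $N$ had the cohomology ring of a projective space other than a sphere, $\tau$ would act trivially in all degrees. Its Lefschetz number would be positive, which is impossible.

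Thus in both cases $N$ is a simply connected homology sphere. It is a topological sphere by the theorems of Smale and Freedman, and it is Zoll by 2.3.3.

The length $L$ is a period of $M$, and $2T$ is a period of $N$. So $L=T$ or $L=2T$. If $L=2T$, then $\tau\ne1$ and $|\pi_1(M)|$ is even. Conversely, if $\pi_1(M)$ contains an involution, then by 3.1.2 $N$ is round and $L/2$ is a period of $M$. Hence $L=2T$. ∎

### §3.2 Main Theorem

In this subsection $X=S^n/\Gamma$ with $n\ge4$, and $M$ is asymptotically isospectral to $X$. We write $N$ for the universal cover of $M$. By Weyl's law, $M$ and $X$ have the same dimension and volume. By 2.3.1(i), they have the same least period $T$.

**3.2.1 Theorem.** *Suppose that $n$ is odd or $\Gamma\ne1$. Then $N$ is a Zoll sphere of length $2\pi$, and $|\pi_1(M)|=|\Gamma|$. If $|\Gamma|$ is even, then $N$ is round.*

**3.2.2 Main Theorem.** *If $\Gamma$ contains a Clifford translation of order other than $1$ or $3$, then $M$ has constant curvature one and is isospectral to $X$.*

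We need two further results. The first concerns any closed manifold, with no spectral hypothesis, and is proved in Section 4.

**3.2.3 Theorem.** *Let a closed manifold of odd dimension $n\ge5$ have periodic geodesic flow of least period $T$. Suppose that for some odd $q\ge5$, the fixed set of $\varphi^{T/q}$ has a component of dimension at least $n$. Then the manifold has constant curvature.*

**3.2.4 Lemma.** *If $\Gamma$ contains a Clifford translation of order $q\ge3$, then the fixed set of $\varphi^{2\pi/q}$ in $SM$ has a component of dimension at least $n$.*

*Proof of Lemma 3.2.4.* Here $n=2m+1$. Put $\ell=2\pi/q$, and take $\mathcal P$ from 2.3.1(ii). For large $j$, the $j$th eigenvalue of $\mathcal P$ is the point of $\rho+\mathbf Z$ nearest to $\mu_j(M)$, and hence the point nearest to $\mu_j(X)$. Therefore, as distributions and modulo a smooth function,
$$\operatorname{Tr}e^{-it\mathcal P}=e^{-i\rho t}F_\Gamma(e^{-it}).$$

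By 2.2.1, $F_\Gamma$ has a pole of order exactly $m+1$ at $e^{-i\ell}$. If $\chi=1$ near $\ell$, the modulus of the integral in 2.3.1(iii) is therefore asymptotic to a positive multiple of $s^m$.

The map $\varphi^\ell$ has finite order, so its fixed set is clean by 2.1.2. That set must be nonempty, and its largest dimension $d$ satisfies $(d-1)/2\ge m$. ∎

*Proof of Theorem 3.2.1.* Suppose first that $n$ is even. Then $X=\mathbf RP^n$, $T=\pi$, and $e^{i\pi\mu_j}\to i^{n-1}$. By 2.3.1(i), the number $\alpha$ of conjugate points in $(0,\pi]$ is odd.

Along a geodesic of $M$, write the normal Jacobi fields vanishing at $0$ as a matrix in a parallel frame. Its determinant vanishes at each conjugate point to order equal to the multiplicity. After time $\pi$ the matrix repeats, up to the holonomy. The holonomy therefore has determinant $(-1)^\alpha=-1$, so the loop is not contractible.

By 3.1.3, $N$ is round of length $2\pi$. Comparing volumes gives $|\pi_1(M)|=2$.

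Now let $n$ be odd, so that 3.1.3 applies. We claim that if $|\Gamma|$ is even, then so is $|\pi_1(M)|$.

Otherwise $L=T=\pi$, and 3.1.1(ii) gives $|\Gamma|=2^n|\pi_1(M)|$. Since $\Gamma$ has only one involution, it contains an element $g$ of order four. As $g^2=-1$, this element is a Clifford translation. By 3.2.4, some geodesic of $M$ closes at time $\pi/2$.

A lift of this geodesic is translated by $\pi/2$ by a deck transformation $\gamma$. Since $L=\pi$, we have $\gamma\ne1$, while $\gamma^2$ has a fixed point. Thus $\gamma$ is an involution, a contradiction. This proves the claim.

Conversely, if $|\pi_1(M)|$ is even, then $M$ has constant curvature by 3.1.3. Rescale both manifolds and apply the claim with their roles exchanged. This shows that $|\Gamma|$ is even.

The two orders thus have the same parity, and 3.1.3 gives $L=2\pi$ in both cases. Comparing volumes gives $|\pi_1(M)|=|\Gamma|$. ∎

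*Proof of Main Theorem 3.2.2, assuming Theorem 3.2.3.* If $|\Gamma|$ is even, then $N$ is round by 3.2.1. If $|\Gamma|$ is odd, then $n$ is odd, $T=2\pi$, and the given Clifford translation has odd order $q\ge5$. In this case $N$ is round by 3.2.4 and 3.2.3.

Since $L=2\pi$, we have $M=S^n/\Gamma'$ for some $\Gamma'$. The multiplicities $d_k$ of $M$ and $X$ agree for large $k$, so $F_\Gamma-F_{\Gamma'}$ is a polynomial. It tends to zero as $z\to\infty$, so it vanishes. ∎

## Section 4: Zoll Spheres with a Symmetry of Odd Order

We now prove Theorem 3.2.3. Let $M$ be the manifold in that theorem and $N$ its universal cover, and write $n=2m+1$. By 3.1.3 and scaling, we may assume that $N$ is a Zoll sphere of length $L=T=2\pi$. Put $\ell=2\pi/q$.

The preimage in $SN$ of the fixed set of $\varphi^\ell$ is the disjoint union, over the deck transformations $\gamma$, of the sets
$$Z_\gamma=\{v\in SN:\ \varphi^\ell v=d\gamma\,v\}.$$
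Fix $\gamma$ such that $Z=Z_\gamma$ has a component of dimension at least $n$. Since the deck group acts freely and $N$ is Zoll, $\gamma$ has order exactly $q$.

### §4.1 A Fibration by Closed Geodesics

**4.1.1 Lemma.** *We have $d(x,\gamma^2x)\ge2\ell$ for all $x\in N$. The projection $Z\to N$ is a diffeomorphism, and $B=Z/S^1$ is a symplectic submanifold of $Q$.*

*Proof.* Let $p$ be a prime dividing $q$, and put $\delta=\gamma^{q/p}$. Then $\delta$ acts symplectically on $Q$. Its fixed set is the disjoint union of $B_1,\dots,B_{p-1}$, where $B_j$ consists of the geodesics that $\delta$ translates by $2\pi j/p$.

Each $B_j$ is a union of closed symplectic submanifolds. Reversing geodesics identifies $B_1$ with $B_{p-1}$. These two sets are disjoint because $p$ is odd.

By Smith's inequality [Br, Chapter III] and 3.1.1(ii), the mod $p$ Betti numbers of the fixed set add up to at most $2m+2$. A closed symplectic manifold of dimension $2k$ contributes at least $k+1$, because of the powers of its symplectic class.

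Now $B\subset B_1$, and $B$ has a component of dimension at least $2m$. So $B_1$ and $B_{p-1}$ each contribute at least $m+1$. It follows that $B_1$ is connected of dimension $2m$, and that $B_j$ is empty for $j\ne1,p-1$. Hence $B=B_1$, and $Z$ is a closed connected $n$-manifold.

A geodesic translated by $\gamma^2$ is fixed in $Q$ by $\gamma$, since $q$ is odd, and hence by $\delta$. So either it or its reverse lies in $B$, and $\gamma^2$ translates it by $\pm2\ell$ modulo $2\pi$. Since $q\ge5$, we have $2\ell<\pi$. By 2.1.1, the least displacement of $\gamma^2$ is $2\ell$.

The geodesics tangent to $Z$ therefore minimize on intervals of length $2\ell$. If $v\in Z$ is based at $x$, then $\gamma x$ lies outside the cut locus of $x$, and
$$v=\ell^{-1}\exp_x^{-1}(\gamma x).$$
This formula gives a smooth left inverse of the projection, defined near its image. So $Z\to N$ is an injective immersion between closed connected $n$-manifolds, and hence a diffeomorphism. ∎

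Thus $Z$ is the graph of a unit vector field $V$ whose integral curves are geodesics. Its flow $\psi_t$ is a free circle action of period $2\pi$, and $\psi_\ell=\gamma$.

The form $\theta=g(V,\cdot)$ is a connection on the circle bundle $N\to B$. Its differential $d\theta$ is the pullback of the symplectic form $\omega$ of $B$. Since $N$ is a homology sphere, the Gysin sequence shows that the Euler class of this bundle generates the ring $H^*(B;\mathbf Z)$. Consequently
$$\int_B|\omega^m|=(2\pi)^m.\tag{4.1}$$

We will show that the maps $\psi_t$ are isometries.

### §4.2 The Volume Inequality

Fix $x\in N$ and the geodesic $c(t)=\psi_tx$. Let $J$ be the standard complex structure on $\mathbf R^{2m}$. Choose a basis of $V_x^\perp$ in which $d\theta(a,b)=-\langle Ja,b\rangle$, and let $G(t)$ be the matrix of $\psi_t^*g$ in this basis. The matrix $G$ is $\ell$-periodic, because $\psi_\ell$ is an isometry.

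Every normal field along $c$ can be written as $Y=d\psi_t\,y(t)$ with $y(t)\in\mathbf R^{2m}$. The condition $Y(t+k\ell)=d\gamma^kY(t)$ says that $y$ is $k\ell$-periodic.

**4.2.1 Lemma.** *For such a field, the index form over one period is*
$$I(y)=\int\big(\langle Gy',y'\rangle-\langle Jy,y'\rangle\big)\,dt .$$
*The Jacobi equation is $(Gy')'=Jy'$.*

*Proof.* Let $A=\nabla V$, acting on $V^\perp$, and let $R=R(\cdot,V)V$. Then $A'+A^2+R=0$. Also $Y'=AY+W$, where $W=d\psi_t\,y'$. Expanding gives
$$|Y'|^2-g(RY,Y)-\frac d{dt}\,g(AY,Y)=|W|^2+g(AY,W)-g(AW,Y).$$
The right side is $|W|^2+d\theta(Y,W)$. Now integrate, using that $\psi_t$ preserves $d\theta$ and that $g(AY,Y)$ is periodic. The stated equation is the Euler–Lagrange equation of $I$. ∎

The form $I$ has three properties.

(a) $I\ge0$ on $2\ell$-periodic functions, by 4.1.1.

(b) $I$ has index $2m$ on $2\pi$-periodic functions, by 3.1.1(i).

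(c) Every solution of $(Gy')'=Jy'$ is $2\pi$-periodic, since $N$ is Zoll.

**4.2.2 Proposition.** *Let $q\ge5$ be odd, and let $G$ be a smooth, $\ell$-periodic, positive definite matrix satisfying* (a), (b) *and* (c). *Then*
$$\frac1\ell\int_0^\ell\sqrt{\det G}\,dt\ \ge\ 2^{-m}.$$
*If equality holds, then $G$ is constant.*

For the Hopf fibration of the unit sphere, one may take $G=\frac12\mathrm{Id}$.

*Proof of Theorem 3.2.3, assuming Proposition 4.2.2.* At $c(t)$, the volume element of $N$ is $\sqrt{\det G(t)}\,|\theta\wedge(d\theta)^m|/m!$. Integrate first along the fibres, and then use (4.1). This gives
$$\operatorname{vol}N\ \ge\ 2\pi\cdot2^{-m}\cdot\frac{(2\pi)^m}{m!}=\frac{2\pi^{m+1}}{m!}=\operatorname{vol}S^{2m+1}.$$

By 3.1.1(ii), equality holds. By continuity it holds on every fibre, so $G$ is constant along every fibre. The flow $\psi_t$ therefore preserves the metric on $V^\perp$. It also preserves $V$ and $\theta$, so it consists of isometries.

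In particular, $\psi_\pi$ is a fixed point free isometric involution. By 3.1.2, $N$ is round. ∎

It remains to prove the proposition. Steps 1 and 2 follow Krein's theory of positive Hamiltonian systems. The estimate in Step 2 is a form of the reverse triangle inequality for positive paths of symplectic matrices; compare [ABP]. Step 3 uses Bott's decomposition of the index form [Bo].

*Proof of Proposition 4.2.2.* Put $H=G^{-1}$ and $\lambda=(\det H)^{1/2m}$. Define symplectic matrices $\Phi(t)$ by
$$\Phi'=JH\Phi,\qquad\Phi(0)=1.$$
If $y$ solves the Jacobi equation, then $\xi=Gy'$ solves $\xi'=JH\xi$, and every solution $\xi$ arises in this way. By (c), $\Phi(\ell)^q=\Phi(2\pi)=1$.

**Step 1.** *For $0<t\le\ell$, the matrix $\Phi(t)$ does not have the eigenvalue $-1$.*

For $t=\ell$ this holds because $q$ is odd. Suppose that $t<\ell$ and $\Phi(t)\xi_0=-\xi_0\ne0$. On $[0,t]$ put $y(s)=-J\Phi(s)\xi_0$. Then $Gy'=Jy$, so the integrand of $I$ vanishes. Also $y(t)=-y(0)$.

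Extend $y$ by a constant on $[t,\ell]$, and then by the rule $y(s+\ell)=-y(s)$. The result is continuous and $2\ell$-periodic, with $I(y)=0$. By (a), it lies in the null space of $I$ and solves the Jacobi equation. But $Gy'$ vanishes on $(t,\ell)$ and equals $\xi_0$ at $0$. This contradicts uniqueness for the equation $\xi'=JH\xi$.

**Step 2.** *For $0<t\le\ell$, the matrix $\Phi(t)$ is symplectically conjugate to a direct sum of rotations $e^{\alpha_jJ}$ with $0<\alpha_j<\pi$. The sum $\Theta(t)=\sum_j\alpha_j$ satisfies $\Theta'\ge m\lambda$.*

By Step 1 we may put
$$S=(\Phi-1)(\Phi+1)^{-1},\qquad C=\Phi(\Phi+1)^{-1}.$$
The identity $\Phi J\Phi^{T}=J$ gives $(\Phi+1)^{-1}J=JC^T$. Hence
$$S'=2(\Phi+1)^{-1}JH\Phi(\Phi+1)^{-1}=2JC^THC .$$
So $S=JD$, where $D(t)=2\int_0^tC^THC\,ds$ is positive definite.

By Williamson's theorem, there is a symplectic basis in which $D(t)$ is a scalar $\sigma_j>0$ on the $j$th complex line. In this basis $\Phi(t)=(1+S)(1-S)^{-1}$ rotates that line by $\alpha_j=2\arctan\sigma_j$.

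Let $\Pi(t)$ be the spectral projection of $\Phi(t)$ for the eigenvalues in the upper half plane. It depends smoothly on $t\in(0,\ell]$. The determinant of $\Phi$ on the range of $\Pi$ is $e^{i\Theta}$. Differentiating its logarithm gives
$$i\Theta'=\operatorname{tr}(\Pi\,\Phi'\Phi^{-1})=\operatorname{tr}(\Pi JH).$$

Evaluate this in the basis just chosen for the given $t$. There $\Pi=(1-iJ)/2$, and the change of basis does not affect $\det H$. The inequality of arithmetic and geometric means gives
$$\Theta'=\tfrac12\operatorname{tr}H\ \ge\ m\lambda .\tag{4.2}$$
Equality means that $H$ is scalar in this basis, that is,
$$JH=i\lambda(2\Pi-1).\tag{4.3}$$

**Step 3.** *We have $\Theta(\ell)\le2m\ell$.*

Since $\Phi(\ell)^q=1$, its angles have the form $\alpha_j=k_j\ell$, with integers $1\le k_j<q/2$. Work in the basis of Step 2 for $t=\ell$. Choose orthonormal $u_1,\dots,u_m\in\mathbf C^{2m}$ with
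$$Ju_j=iu_j,\qquad\Phi(\ell)u_j=e^{i\alpha_j}u_j.$$

Extend $I$ to a Hermitian form, linear in the first variable. The $2\pi$-periodic functions split $I$-orthogonally into the spaces on which $y(t+\ell)=\zeta y(t)$, where $\zeta^q=1$. Take $\zeta=e^{i\beta}$, with $\beta=k\ell$ and $1\le k<q/2$.

Given $b=\sum_j b_ju_j$, put $y_0(t)=-J\Phi(t)Jb$. Then
$$Gy_0'=Jy_0,\qquad y_0(0)=b,\qquad y_0(\ell)=\sum_j e^{i\alpha_j}b_ju_j.$$
Add the constant vector
$$w=\sum_j\frac{e^{i\alpha_j}-e^{i\beta}}{e^{i\beta}-1}\,b_ju_j .$$
The function $y=y_0+w$ satisfies $y(\ell)=\zeta y(0)$, so it extends to an element of the $\zeta$-space. The integral defining $I(y)$, taken over $[0,\ell]$, equals
$$-\langle Jw,\,y_0(\ell)-y_0(0)\rangle
=-2\sum_j|b_j|^2\,\frac{\sin\frac{\alpha_j-\beta}2\,\sin\frac{\alpha_j}2}{\sin\frac\beta2}.$$

This is negative definite in those $b_j$ for which $k_j>k$. So $I$ has index at least $\#\{j:k_j>k\}$ on the $\zeta$-space. By complex conjugation, the same holds on the $\bar\zeta$-space. Summing over $k$ and using (b), we obtain
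$$2m\ \ge\ 2\sum_j(k_j-1).$$
Thus $\sum_j k_j\le2m$, which proves Step 3.

**Conclusion.** Since $\Theta(t)\to0$ as $t\to0$, Steps 2 and 3 give $\frac1\ell\int_0^\ell\lambda\,dt\le2$. As $\sqrt{\det G}=\lambda^{-m}$, Jensen's inequality gives the asserted bound.

Suppose that equality holds. Then $\lambda\equiv2$, and equality holds in (4.2) for all $t\in(0,\ell]$. By (4.3), $\Phi'=JH\Phi$ commutes with $\Pi$. Differentiating $[\Phi,\Pi]=0$ therefore gives $[\Phi,\Pi']=0$.

On the other hand, differentiating $\Pi^2=\Pi$ shows that $\Pi'$ maps the range of $\Pi$ into its kernel, and the kernel into the range. The spectra of $\Phi$ on these two spaces are disjoint. Hence $\Pi'=0$, and by (4.3) $H$ is constant. ∎

**Remark.** The argument breaks down for $q=3$. In that case $2\ell>\pi$, and property (a) fails even on the round sphere.

## Section 5: Examples and Consequences

**5.1 Corollary.** *Let $X=S^n/\Gamma$ be homogeneous, with $n\ge2$ and $\Gamma\ne1,\mathbf Z_3$. Then $X$ is spectrally determined. If $n\ge4$, every closed manifold asymptotically isospectral to $X$ is isometric to $X$.*

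*Proof.* We use Wolf's classification [Wo, §2.7]. A spherical space form is homogeneous if and only if its deck group consists of Clifford translations. The group is then cyclic, binary dihedral, binary tetrahedral, binary octahedral or binary icosahedral. The space form is determined up to isometry by $n$ and the isomorphism type of the group.

In particular, $\Gamma$ satisfies the hypothesis of 3.2.2. So any competitor is a space form $S^n/\Gamma'$ isospectral to $X$. For $n=2,3$ the same conclusion follows from the heat invariants [T1].

The rest is Ikeda's theorem [I2], for which we give a short argument. The volumes give $|\Gamma'|=|\Gamma|$, which settles the case of even $n$. It also shows that $-1$ lies in both groups or in neither.

For odd $n$, Lemma 2.2.1 shows that $\Gamma$ and $\Gamma'$ contain equally many Clifford translations of each displacement in $(0,\pi)$. Thus $\Gamma'$ consists of Clifford translations, and it has as many elements of each order as $\Gamma$. The groups in Wolf's list are distinguished by their order together with their largest element order. ∎

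**Example I: Lens spaces.** The Main Theorem applies to $L(q;s_0,\dots,s_m)$ whenever $q$ is even. It also applies whenever $q$ has a divisor $d\ge5$ such that $s_j\equiv\pm s_0\pmod d$ for all $j$. The spaces $L(q;1,\dots,1)$ with $q\ne1,3$ are spectrally determined.

**Example II: Irreducible groups.** Suppose that $\Gamma$ acts irreducibly on $\mathbf R^{n+1}$. For central $g$, the symmetric matrix $g+g^{-1}$ commutes with $\Gamma$ and is therefore scalar. So $g$ is a Clifford translation. The centre of $\Gamma$ is cyclic, and the Main Theorem applies unless its order is $1$ or $3$.

**Example III: Zoll spheres.** Every $S^n$ carries smooth families of nonround Zoll metrics of length $2\pi$ that start at the round metric [Bes, Chapter 4]. Along a compact family, the large $\mu_j$ lie uniformly within $O(1/k)$ of the numbers $k+\rho$ [W2]. By continuity, no large $\mu_j$ passes from one cluster to another. These metrics are therefore asymptotically isospectral to the round one, and the Main Theorem is false for $\Gamma=1$.

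In odd dimensions $n\ge5$, Theorem 3.2.1 gives a converse. Every manifold asymptotically isospectral to $S^n$ is a Zoll sphere of length $2\pi$. In particular, it has the marked length spectrum of $S^n$.

Finally, the quotients in the Main Theorem can also be recognized from their geodesic flows.

**5.2 Corollary.** *Let $n\ge5$ be odd, and let $\Gamma$ be as in the Main Theorem. If there is a homeomorphism $SM\to S(S^n/\Gamma)$ commuting with the geodesic flows, then $M$ has constant curvature one.*

*Proof.* The two manifolds have the same dimension and the same least period. Moreover $\pi_1(M)\cong\pi_1(SM)\cong\Gamma$. By 3.1.3, the universal cover of $M$ is a Zoll sphere of length $2\pi$, and it is round if $|\Gamma|$ is even.

Suppose that $|\Gamma|$ is odd, and take a Clifford translation of displacement $2\pi/q$ with $q\ge5$. The unit vectors tangent to its Hopf circles project to an $n$-manifold fixed by $\varphi^{2\pi/q}$. The corresponding fixed set in $SM$ therefore has a component of dimension at least $n$, and Theorem 3.2.3 applies. ∎
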